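\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide,hyperref}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\II}{\mathrm{II}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{proposition*}{Proposition}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[Calder\'on-Zygmund inequalities in a conformal class]
{Calder\'on-Zygmund inequalities for immersions in a conformal class}
\author{Claude}
\date{Autonomous unpublished manuscript}

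\begin{abstract}
For $1<p<m$, we bound the $L^p$-norm of the second fundamental form of a closed immersed $m$-manifold in $\IR^n$ by the $L^p$-norm of its mean curvature, with a constant that depends on the induced metric only through its conformal class. For surfaces, only the Euler characteristic enters. The range of exponents is optimal, apart from the Gauss-Bonnet case $p=m=2$. The inequality extends to noncompact sources and to Riemannian targets with positive harmonic radius.
\end{abstract}

\maketitle

\section*{Introduction and main results}

Consider an isometric immersion $\psi:(M,g)\to(N,h)$, where $m=\dim M\geq2$ and $n=\dim N$. Write $\II_\psi$ for its second fundamental form and $\H_\psi$ for the trace of $\II_\psi$. G\"uneysu and Pigola \cite{GP} asked what must be known about $(M,g)$ for an $L^p$-bound on $\H_\psi$ to imply one on $\II_\psi$. For compact $M$ and $1<p<\infty$ they proved such an estimate in terms of a lower Ricci bound and the harmonic radius of $g$. These hypotheses prevent $g$ from degenerating. Other known estimates exclude degeneration extrinsically. They concern, for example, hypersurfaces that are $C^1$-close to a fixed one \cite{DDM}, or surfaces with Willmore energy below $8\pi$ when $p>2$ \cite{KLL}.

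The classical exception is $p=m=2$. For a closed surface in $\IR^n$, the Gauss-Bonnet theorem gives
\begin{equation}\label{GB}
\|\II_\psi\|_2^2=\|\H_\psi\|_2^2-4\pi\chi(M).
\end{equation}
This identity is unaffected by necks, branch points and bubbles. For this reason it is basic in the study of the Willmore functional \cite{KL} and, in Ilmanen's localized form \cite{Ilm}, of mean curvature flow. We show that an estimate of the same strength holds in every dimension and for a whole interval of exponents. For closed $M$, define the conformal invariant
\[
\cV[g]:=\inf\{\vol(M,g_0):\ g_0\text{ is conformal to }g,\ |\sec_{g_0}|\leq1\}<\infty .
\]
It is a sectional curvature variant of Hassannezhad's min-conformal volume \cite{Ha}. On a connected surface, uniformization gives $\cV[g]\leq2\pi|\chi(M)|$ for every $g$.

\begin{theorem*}
Let $1<p<m$. There is a constant $C=C(m,n,p)$ such that every isometric immersion $\psi$ of a closed $m$-manifold $(M,g)$ into $\IR^n$ satisfies
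\begin{equation}\label{eucl}
\|\II_\psi\|_p\leq C\big(1+\cV[g]^{1/m}\big)\|\H_\psi\|_p .
\end{equation}
In particular, every immersion of a closed connected surface into $\IR^n$ satisfies
\[
\|\II_\psi\|_p\leq C(n,p)\big(1+|\chi(M)|\big)^{1/2}\|\H_\psi\|_p,\qquad 1<p<2 .
\]
\end{theorem*}

There is no assumption on the curvature, injectivity radius, volume or diameter of $g$, on the multiplicity of $\psi$, or on the size of $\H_\psi$. Hutchinson \cite{Hu} proved that integral curvature varifolds with bounded mass and with second fundamental form bounded in $L^p$, $p>1$, form a compact class. We therefore obtain:

\begin{corollary*}
Let $1<p<m$ and let $\psi_k:(M_k,g_k)\to\IR^n$ be isometric immersions of closed connected $m$-manifolds. Suppose that $\vol(M_k)$, $\|\H_{\psi_k}\|_p$ and $\cV[g_k]$ are bounded; for surfaces, the last bound follows from a genus bound. Then a subsequence of the associated varifolds converges to an integral curvature varifold whose second fundamental form lies in $L^p$.
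\end{corollary*}

Inequality \eqref{eucl} is a special case of our main result, which allows noncompact sources and the same targets as \cite{GP}. We write $r_{1,1/2}$ for the $C^{1,1/2}$-harmonic radius; see Section \ref{notation}.

\begin{theoremA}\label{main}
Let $1<p<m$ and $\kappa>0$. Let $(M,g_0)$ be a complete $m$-manifold with
\[
|\sec_{g_0}|\leq\kappa^2\qquad\text{or}\qquad r_{1,1/2}(M,g_0)\geq\kappa^{-1},
\]
and let $(N,h)$ be a complete connected $n$-manifold with $r_{1,1/2}(N)>0$. If $\psi:M\to N$ is an immersion whose induced metric has the form $g=\rho^2g_0$, $\rho>0$, then
\[
\|\II_\psi\|_p+\|d\log\rho\|_p\leq C\Big(\|\H_\psi\|_p+\big\|\kappa\rho^{-1}+r_{1,1/2}(N)^{-1}\big\|_p\Big).
\]
Here all norms refer to $g$, and $C$ depends only on $m$, $n$ and $p$.
\end{theoremA}

For closed $M$, H\"older's inequality gives $\|\rho^{-1}\|_p\leq\vol(M,g_0)^{1/m}\vol(M,g)^{1/p-1/m}$. Taking $\kappa=1$ and optimizing over $g_0$ yields the next statement.

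\begin{corollaryA}\label{closed}
If $(M,g)$ is closed, $N$ is as above and $1<p<m$, then every isometric immersion $\psi:M\to N$ satisfies
\[
C^{-1}\|\II_\psi\|_p\leq\|\H_\psi\|_p+\cV[g]^{\frac1m}\vol(M)^{\frac1p-\frac1m}+r_{1,1/2}(N)^{-1}\vol(M)^{\frac1p},
\]
where $C=C(m,n,p)$.
\end{corollaryA}

For $N=\IR^n$ the last term vanishes. The Michael-Simon inequality, applied to the constant function, gives $\vol(M)^{1/p-1/m}\leq C\|\H_\psi\|_p$, and \eqref{eucl} follows. The choice $g_0=g$ in Theorem \ref{main} recovers the estimate for immersions in \cite{GP} when $p<m$, without the Ricci bound and without the diameter term that appear there.

The restrictions in these results are necessary, as we prove in the appendix.

\begin{proposition*}
The quotient $\|\II_\psi\|_p/\|\H_\psi\|_p$ is unbounded
\begin{itemize}
\item[(a)] among conformal immersions of the round $S^m$ into some $\IR^{n(m)}$, if $p=1$, if $p>m$, or if $p=m\geq3$;
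\item[(b)] among closed connected surfaces in $\IR^3$ of unrestricted genus, if $1\leq p<\infty$;
\item[(c)] among immersions of any fixed closed $m$-manifold into $\IR^{2m}$, if $m\geq3$ and $1\leq p<\infty$.
\end{itemize}
\end{proposition*}

In view of \eqref{GB}, a bound for this quotient in terms of the conformal class therefore holds exactly when $1<p<m$ or $p=m=2$. A bound in terms of the manifold alone holds exactly when $m=2$ and $1<p\leq2$.

We close with a description of the proof and its sources. For flat $g_0$ and $N=\IR^n$, the immersion solves the $m$-Laplace system $\dv(\rho^{m-2}\nabla\psi)=\rho^m\H_\psi$, with $\rho=|\nabla\psi|/\sqrt m$. De Filippis, Kuusi and Mingione \cite{DKM1,DKM2} have recently proved unweighted $L^p$-bounds for the derivative of the flux in scalar equations of this type. Theorem \ref{main} is a bound for the system with the weight $\rho^{m(1-p)}$. This weight is a negative power of the gradient of the unknown, and the volume measure $\rho^mdx$ obeys no uniform doubling condition.

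We use the level set method of \cite{CP,AM}. On a ball, we compare $\psi$ either with an $m$-harmonic map or with a solution of a linear system; the same alternative appears in \cite{DKM2}. The $m$-harmonic maps that arise are conformal and minimal, so their induced metrics have nonpositive Ricci curvature. By the relation between Ricci curvature and the $m$-Laplacian exploited by Ma and Qing \cite{MQ}, the function $\log\rho$ is then $m$-subharmonic. This produces the exponent $m$. (See \cite{Ik,Ili} for recent results on the critical sets of such maps, which we do not use.) Balls alone cannot account for long necks. We therefore cover by annuli of arbitrary modulus, in the spirit of the decompositions in \cite{CDPX,GNY}, and we show that volume decays exponentially towards the middle of an annulus on which the mean curvature is small.

\section{Some notation}\label{notation}

Manifolds and immersions are smooth. We fix $1<p<m$ and set
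\[
q=\frac{1+p}2,\qquad s=\frac{p+m}2,\qquad \alpha=\frac{m-q}q,\qquad q^*=\frac{mq}{m-q},\qquad m'=\frac m{m-1},
\]
so that $1<q<p<s<m$. The notation $X\lesssim Y$, or $X=O(Y)$, means $|X|\leq CY$ with $C=C(m,n,p)$, and $X\approx Y$ means $X\lesssim Y\lesssim X$. The symbols $\nabla$, $\dv$, $\Delta$, $B_r(x)$ and $B_r=B_r(0)$ are Euclidean, $|S|$ is the Lebesgue measure of $S$, and $tB$ is the concentric dilate of a ball $B$. An \emph{annulus} $A\subset\IR^m$ and its enlargement $A^*$ are sets of the form
\[
A=\{r_1\leq|x-x_0|\leq r_2\},\qquad A^*=\{r_1/2<|x-x_0|<2r_2\},\qquad0\leq r_1<r_2 .
\]
In particular, closed balls are annuli.

We use the harmonic radius of \cite{GP} only through the following property, which results from its definition after a linear change of coordinates. If $0<R<r_{1,1/2}(N)$, then each geodesic ball $B^N_R(y)$ carries a chart $z$ with
\[
z(y)=0,\qquad h_{ij}(y)=\delta_{ij},\qquad \tfrac14I\leq(h_{ij})\leq4I,\qquad|\partial h_{ij}|\lesssim R^{-1}.
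\]
The image of $z$ contains $\{|z|<R/2\}$. Multiplying $z$ by a cut-off function at scale $R$, we get a smooth map $F_y:N\to\IR^n$ with
\begin{equation}\label{F}
|dF_y|\lesssim1,\qquad|\Hess F_y|\lesssim R^{-1},\qquad|F_y^*g_{\IR^n}-h|\lesssim\min\{1,\dist_N(\cdot,y)/R\}.
\end{equation}

Let $0<\delta\leq1/2$. A \emph{$\delta$-patch} on an open set $U\subset\IR^m$ consists of a target $N$ as in Theorem \ref{main}, a number $0<R<r_{1,1/2}(N)$, a smooth metric $\gamma$ on $U$ with $|\gamma-I|\leq\delta$, and an immersion $\psi:U\to N$ with $\psi^*h=\rho^2\gamma$. To a patch we attach
\[
d\mu=\rho^mdx,\qquad a=|\II_\psi|+\frac{|\nabla\rho|}{\rho^2},\qquad b=|\H_\psi|+\frac1R+\frac{|\nabla\gamma|}\rho,\qquad G=a+\frac b\delta .
\]
These objects are invariant under translations and dilations of $U$, where $\gamma(x),\rho(x)$ become $\gamma(rx),r\rho(rx)$. Replacing $(h,R)$ by $(t^2h,tR)$ multiplies $\mu$ by $t^m$ and divides $a,b,G$ by $t$. For $\lambda>0$ we also define the measure
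\[
\nu_\lambda(S)=\lambda^{-q}\int_{S\cap\{G>\lambda/2\}}G^q\,d\mu .
\]
It satisfies
\begin{equation}\label{nu}
\int_SG^q\,d\mu\leq\lambda^q\big(\nu_\lambda(S)+\tfrac12\mu(S)\big).
\end{equation}
On a patch, norms and convergence in measure refer to $dx$ unless $\mu$ is indicated.

Finally, we denote the columns of an $n\times m$ matrix $\Omega$ by $\Omega_i$ and sum over repeated indices. For a smooth nowhere vanishing matrix field $Q$ on a closed ball $\bar D$, put
\[
\cD_Q\Omega=\Big((\partial_i\Omega_k-\partial_k\Omega_i)_{i,k},\ \ \partial_i\Omega_i+(m-2)|Q|^{-2}\langle Q,\partial_i\Omega\rangle Q_i\Big).
\]
For a gradient $P\neq0$ one has $\cD_PP=(0,|P|^{2-m}\dv(|P|^{m-2}P))$. The symbol of $\cD_Q$ at $\xi\neq0$ is injective. Indeed, its first component vanishes only on matrices $v\otimes\xi$, and on these the second component has inner product at least $|\xi|^2|v|^2$ with $v$. The standard interior estimates for elliptic systems thus give, for $D'\Subset D$ and $1<t<\infty$,
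\begin{gather}
\|\nabla\Omega\|_{L^t(D')}\leq C\big(\|\cD_Q\Omega\|_{L^t(D)}+\|\Omega\|_{L^t(D)}\big),\label{ell1}\\
\sup_{D'}|\nabla\Omega|\leq C\|\Omega\|_{L^t(D)}\qquad\text{if }\cD_Q\Omega=0.\label{ell2}
\end{gather}
Here $C$ depends on $Q$ only through $\inf|Q|$ and bounds for finitely many derivatives.

\section{Proof of Theorem \ref{main}}

The core of the paper is the following local inequality.

\begin{theorem}\label{local}
There are $\delta>0$ and $C>0$, depending only on $m,n,p$, such that every $\delta$-patch on $B_1$ satisfies
\[
\int_{B_{1/2}}a^p\,d\mu\leq C\int_{B_1}(b+\rho^{-1})^p\,d\mu .
\]
\end{theorem}

We need five lemmas. The first contains everything that we use about the target.

\begin{lemma}\label{basic}
Consider a $\delta$-patch on $U$. For $y\in N$ put
\[
P=\nabla(F_y\circ\psi),\qquad\theta=\min\{1,\delta+\dist_N(\psi,y)/R\},\qquad\omega=\theta a+b .
\]
Then
\begin{gather}
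|P|\lesssim\rho,\qquad|P^TP-\rho^2I|\lesssim\theta\rho^2,\qquad|\nabla P|\lesssim G\rho^2,\label{P1}\\
a\lesssim\rho^{-2}|\nabla P|+\omega,\qquad|\dv(|P|^{m-2}P)|\lesssim\omega\rho^m.\label{P2}
\end{gather}
Moreover, for $0<\tau\leq1$ and every compactly supported Lipschitz function $u\geq0$ on $U$,
\begin{equation}\label{sob}
\Big(\int u^{m'}d\mu\Big)^{1/m'}\lesssim\int\Big(\frac{|\nabla u|}\rho+\Big(\tau a+\frac b\tau\Big)u\Big)d\mu .
\end{equation}
\end{lemma}

\begin{proof}
The first two bounds in \eqref{P1} follow from \eqref{F}. Let $\varphi=\log\rho$ and $\varphi_i=\partial_i\varphi$. The Christoffel symbols of $\rho^2\gamma$ are
\[
\Gamma^k_{ij}=\delta_{jk}\varphi_i+\delta_{ik}\varphi_j-\delta_{ij}\varphi_k+O(\delta|\nabla\varphi|+|\nabla\gamma|).
\]
With $S_{ij}=dF_y(\II_\psi(\partial_i,\partial_j))$, the chain rule gives
\begin{equation}\label{chain}
\partial_iP_j=\varphi_iP_j+\varphi_jP_i-\delta_{ij}\varphi_kP_k+S_{ij}+O(\omega\rho^2).
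\end{equation}
Hence $|\nabla P|\lesssim(a+b)\rho^2$. This proves \eqref{P1}, and it proves \eqref{P2} wherever $\theta$ exceeds a small constant. Elsewhere, $|P|\approx\rho$ and $|S|\approx\rho^2|\II_\psi|$. Since $\II_\psi$ is normal, $\langle S_{ij},P_k\rangle=O(\theta a\rho^3)$, and since its trace is $\H_\psi$, we have $S_{ii}=O(\omega\rho^2)$. Thus \eqref{chain} gives
\[
\langle\partial_iP,P\rangle=\varphi_i|P|^2+O(\omega\rho^3),\qquad\partial_iP_i=(2-m)\varphi_iP_i+O(\omega\rho^2).
\]
The first identity bounds $\nabla\varphi$ in terms of $\nabla P$, and then \eqref{chain} bounds $S$. This is the first part of \eqref{P2}. The two identities together give the second part.

The Michael-Simon inequality \cite{MS} states that $\|u\|_{m'}\leq C(m)\int(|du|+|\H|u)$ for compactly supported $u\geq0$ on any immersed $m$-manifold in Euclidean space. Choose a small $c=c(m,n)>0$ and a maximal $c\tau R$-separated set $\{y_i\}\subset N$. The charts of Section \ref{notation} show that the balls $B^N_{2c\tau R}(y_i)$ have bounded overlap. So they carry a Lipschitz partition of unity $\{\chi_i\}$ with $\sum|d\chi_i|\lesssim(\tau R)^{-1}$. By \eqref{F}, the map $F_{y_i}\circ\psi$ is an immersion on the preimage of the $i$-th ball. Its induced metric is comparable to $\psi^*h$, with relative error $O(\tau)$. Its mean curvature is therefore $O(|\H_\psi|+\tau|\II_\psi|+R^{-1})$. Apply the Michael-Simon inequality to $(\chi_i\circ\psi)u$ and sum over $i$ to get \eqref{sob}.
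\end{proof}

The next lemma concerns the limit maps. It explains the restriction $p<m$.

\begin{lemma}\label{limit}
Let $X\in W^{1,m}(B_2,\IR^n)$ and $P=\nabla X$. Suppose that $\dv(|P|^{m-2}P)=0$ weakly, that $P^TP=\rho^2I$ with $\rho\geq0$, and that $\int_{B_2}\rho^mdx\leq1$. Then $P$ is H\"older continuous on $B_{7/4}$, with exponent and norm controlled by $m$ and $n$, it is smooth on $\{\rho>0\}$, and
\[
\int_{B_1\cap\{\rho>0\}}\big(\rho^{-2}|\nabla P|\big)^s\rho^m\,dx\lesssim1 .
\]
\end{lemma}

\begin{proof}
The H\"older estimate is Uhlenbeck's theorem \cite{Uh}. Smoothness on the open set $\{\rho>0\}$ follows from Schauder theory. On this set $X$ is a minimal immersion, so the metric $e^{2\varphi}dx^2$, $\varphi=\log\rho$, has nonpositive Ricci curvature by the Gauss equation. Its Ricci tensor is
\[
-(m-2)(\nabla^2\varphi-d\varphi\otimes d\varphi)-\big(\Delta\varphi+(m-2)|\nabla\varphi|^2\big)I .
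\]
For $m=2$ this says $\Delta\varphi\geq0$. For $m\geq3$ we evaluate it on $\nabla\varphi$. In both cases,
\[
\dv(|\nabla\varphi|^{m-2}\nabla\varphi)\geq0\qquad\text{on }\{\rho>0\}.
\]
We now use a Caccioppoli estimate of the kind familiar from \cite{Li}. Put $\beta=m-s>0$, and let $\chi$ be a cut-off function between $B_{3/2}$ and $B_{7/4}$. For $\eta>0$, the function $\chi^m(\rho^\beta-\eta)_+$ has compact support in $\{\rho>0\}$. Testing with it gives
\[
\beta\int_{\{\rho^\beta>\eta\}}\chi^m\rho^\beta|\nabla\varphi|^m\leq m\int_{\{\rho^\beta>\eta\}}\chi^{m-1}\rho^\beta|\nabla\varphi|^{m-1}|\nabla\chi| .
\]
Apply H\"older's inequality, recall that $\rho\lesssim1$ on $B_{7/4}$, and let $\eta\to0$. As $s<m$, we obtain
\begin{equation}\label{cacc}
\int_{B_{3/2}\cap\{\rho>0\}}\rho^\beta(1+|\nabla\varphi|)^s\,dx\lesssim1 .
\end{equation}

The field $E=P/\rho$ has norm $\sqrt m$ and satisfies
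\[
\partial_iE_k-\partial_kE_i=\varphi_kE_i-\varphi_iE_k,\qquad\partial_iE_i=(1-m)\varphi_iE_i .
\]
Let $\tilde\chi$ be a cut-off function between $B_1$ and $B_{3/2}$. By \eqref{cacc}, the divergence and the curl of $\Omega=\tilde\chi(\rho^{\beta/s}-\eta)_+E$ have $L^s$-norm $\lesssim1$. The Euclidean Calder\'on-Zygmund inequality $\|\nabla\Omega\|_s\lesssim\|\dv\Omega\|_s+\|\curl\Omega\|_s$ and \eqref{cacc} give, as $\eta\to0$,
\[
\int_{B_1\cap\{\rho>0\}}\rho^\beta|\nabla E|^s\,dx\lesssim1.
\]
Since $|\nabla P|\lesssim\rho(|\nabla E|+|\nabla\varphi|)$, the claim follows.
\end{proof}

We transfer this estimate to patches by compactness. It is essential that $C_0$ below does not depend on $K$.

\begin{lemma}\label{ball}
There are $\varepsilon_0\in(0,1)$ and $C_0$, depending only on $m,n,p$, and for each $K\geq2$ a number $\delta_K>0$, with the following property. Consider a $\delta$-patch on a ball $B$, with $\delta\leq\delta_K$, and numbers $\lambda,V>0$ such that
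\[
\mu(B)\leq V,\qquad\int_BG^q\,d\mu\leq\lambda^qV .
\]
Suppose that either {\rm(i)} $\lambda^mV=1$, or {\rm(ii)} $\lambda^mV\leq\varepsilon_0^m$ and $\mu(B)=V$. Then
\[
\mu\big(\tfrac12B\cap\{a>K\lambda\}\big)\leq C_0K^{-s}V .
\]
In case {\rm(ii)} one also has $\mu(B)\leq C_0\,\mu(\frac1{10}B)$.
\end{lemma}

\begin{proof}
By scaling, assume $B=B_2$ and $V=1$. Then $\lambda\leq1$ and $\int G\,d\mu\leq1$. Put $w=\rho^\alpha$, so that $w^{q^*}=\rho^m$. Since $\alpha+1=m/q$, the bounds \eqref{P1} give, for any choice of $y$,
\begin{equation}\label{w}
\|\nabla w\|_{L^q(B_2)}+\|\nabla(\rho^{\alpha-1}P)\|_{L^q(B_2)}\lesssim\lambda .
\end{equation}
In case (ii) we have $\|w\|_{q^*}=1$ and $\lambda\leq\varepsilon_0$. For small $\varepsilon_0$, the Sobolev-Poincar\'e inequality shows that the mean value $\bar w$ satisfies
\begin{equation}\label{flat}
\|w-\bar w\|_{L^{q^*}(B_2)}\lesssim\lambda,\qquad\bar w\approx1 ,
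\end{equation}
and hence that $\mu(B_{1/5})\gtrsim1$. This is the last assertion.

Now fix $K$ and take any sequence of normalized patches as in the statement, with $\delta_j\to0$ and $\lambda_j\to\lambda\in[0,\varepsilon_0]\cup\{1\}$. It suffices to prove that, along a subsequence,
\begin{equation}\label{goal}
\limsup_j\mu_j\big(B_1\cap\{a_j>K\lambda_j\}\big)\lesssim K^{-s}.
\end{equation}
We may assume $\inf_j\mu_j(B_2)>0$. Since $\|b_j\|_{L^q(\mu_j)}\leq\delta_j\lambda_j$, this implies $R_j\to\infty$.

\smallskip
\emph{Step 1: the limit map.} Integration along segments gives
\[
\int_{B_2}\int_{B_2}\dist_{N_j}(\psi_j(x),\psi_j(x'))\,dx\,dx'\lesssim\int_{B_2}\rho_j\,dx\lesssim1 .
\]
We can therefore choose the points $y_j$ in Lemma \ref{basic} so that $\theta_j\to0$ in measure. By \eqref{w}, \eqref{P1} and Rellich's theorem, we may assume that $\rho_j\to\rho$ and $P_j\to P$ almost everywhere, with $P^TP=\rho^2I$ and $\int\rho^m\leq1$. The estimate \eqref{w}, and in case (ii) also \eqref{flat}, passes to the limit.

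We claim that volume does not concentrate. Let $\chi$ be a cut-off function in $B_2$ and $T>2$. Apply \eqref{sob} with
\[
\tau=\sqrt{\delta_j},\qquad u=\chi\min\Big\{1,\frac{(\log(\rho_j/T))_+}{\log T}\Big\}.
\]
Since $\tau a_j+b_j/\tau=\sqrt{\delta_j}\,G_j$, we get
\[
\mu_j\big(\{\chi=1\}\cap\{\rho_j>T^2\}\big)^{1/m'}\lesssim\frac{\|\nabla\chi\|_\infty}T+\frac1{\log T}+\sqrt{\delta_j}.
\]
Letting $j\to\infty$ and then $T\to\infty$, we conclude that $\rho_j\to\rho$ and $P_j\to P$ in $L^m_{\rm loc}(B_2)$. By H\"older's inequality, $\int\omega_j\,d\mu_j\to0$ on compact subsets of $B_2$. By \eqref{P2}, the field $P$ is therefore the gradient of a map to which Lemma \ref{limit} applies.

\smallskip
\emph{Step 2: the case $\lambda>0$.} We first check that
\begin{equation}\label{lims}
\int_{B_1\cap\{\rho>0\}}\big(\rho^{-2}|\nabla P|\big)^s\rho^m\,dx\lesssim\lambda^s .
\end{equation}
For $\lambda=1$ this is Lemma \ref{limit}. Let $\lambda\leq\varepsilon_0$. If $\varepsilon_0$ is small, the H\"older bound for $P$ and \eqref{flat} give $\rho\approx1$ on $B_{3/2}$. Hence $P$ has uniform derivative bounds on $B_{5/4}$, and \eqref{w} gives $\|\nabla P\|_{L^q(B_{5/4})}\lesssim\lambda$. Apply \eqref{ell2}, with $Q=P$, to $P$ minus its mean value. This gives $\sup_{B_1}|\nabla P|\lesssim\lambda$, and \eqref{lims} follows.

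Next, let $D\Subset\{\rho>0\}$ be a ball. Choose $\zeta\in C_c^\infty(0,\infty)$ equal to $1$ near $\rho(\bar D)$ and put $\Omega_j=\zeta(\rho_j)P_j$. By \eqref{P1}, these fields are bounded in $L^\infty(D)\cap W^{1,q}(D)$. They converge to $P$ almost everywhere, and they agree with $P_j$ on open subsets of $D$ whose measure tends to $|D|$. On those subsets $G_j$ is bounded in $L^q(dx)$. Consequently $\omega_j$ and $|P_j-P||\nabla P_j|$ tend to zero in measure on $D$.

By \eqref{P2} and the identity $\cD_PP_j=\cD_{P_j}P_j+(\cD_P-\cD_{P_j})P_j$, valid where $P_j\neq0$, it follows that $\cD_P\Omega_j\to0$ in measure. This sequence is bounded in $L^q(D)$, so it tends to zero in $L^t(D)$ for $1<t<q$. As $\cD_PP=0$, estimate \eqref{ell1} gives $\nabla\Omega_j\to\nabla P$ in $L^t_{\rm loc}(D)$. By \eqref{P2} again,
\[
a_j\leq C\rho^{-2}|\nabla P|+o(1)\qquad\text{on }\{\rho>0\},
\]
where $C=C(m,n,p)$ and $o(1)$ tends to zero in measure. Since $\rho_j^m\to\rho^m$ in $L^1(B_1)$, Chebyshev's inequality and \eqref{lims} give \eqref{goal}.

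\smallskip
\emph{Step 3: the case $\lambda=0$.} By \eqref{w} and \eqref{flat}, we have $\rho=|B_2|^{-1/m}$, and $P$ is a constant matrix. Define $\Omega_j$ on all of $B_2$ as in Step 2, with $\zeta$ depending only on $m$. Let $\bar\Omega_j$ be its mean value and put $\Xi_j=(\Omega_j-\bar\Omega_j)/\lambda_j$. Then $\|\Xi_j\|_{W^{1,q}(B_2)}\lesssim1$. Both $\omega_j/\lambda_j$ and $|P_j-P||\nabla P_j|/\lambda_j$ tend to zero in measure. As before, $\cD_P\Xi_j\to0$ in $L^t(B_2)$ for $1<t<q$.

By Rellich's theorem and \eqref{ell1}, a subsequence of $\Xi_j$ converges in $W^{1,t}_{\rm loc}(B_2)$ to a solution of $\cD_P\Xi=0$. By \eqref{ell2}, $\sup_{B_1}|\nabla\Xi|\lesssim1$. Hence $a_j/\lambda_j\leq C+o(1)$ on $B_1$, with $C=C(m,n,p)$. The left side of \eqref{goal} therefore vanishes if $K>C$. If $K\leq C$, it is at most $1\leq C^sK^{-s}$.
\end{proof}

On annuli the same estimate holds up to a logarithm, uniformly in the modulus.

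\begin{lemma}\label{annulus}
There is $\varepsilon=\varepsilon(m,n,p)\in(0,\varepsilon_0]$ with the following property. Let $K\geq2$, $\delta\leq\min\{\delta_K,K^{-2s}\}$, $\lambda>0$ and $V=(\varepsilon/\lambda)^m$. Let $A$ be an annulus with radii $r_1<r_2$, and consider a $\delta$-patch on $A^*$. Suppose that $\nu_\lambda(A^*)\leq V$ and that $A^*$ contains a ball $D$ of radius $r_2/4$ with $\mu(D)\leq V$. Then
\[
\mu\big(A\cap\{a>K\lambda\}\big)\lesssim K^{-s}(\log K)\,V .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a volume bound.} We show that, for small $\varepsilon$,
\begin{equation}\label{mass}
\mu(A^*)\leq\lambda^{-m},\qquad\int_{A^*}G^q\,d\mu\leq\lambda^{q-m}.
\end{equation}
Normalize $x_0=0$, $r_2=1$ and $V=1$, so that $\lambda=\varepsilon$. The sets $A^*$ are John domains uniformly in $r_1\in[0,1)$. Thus $\|u\|_{L^{q^*}(A^*)}\lesssim\|\nabla u\|_{L^q(A^*)}$ whenever $u$ vanishes on half of $D$.

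Choose $T=T(m)$ with $T^{-m}\leq|D|/2$. Then $\rho\leq T$ on half of $D$. For $k\geq0$ put
\[
T_k=2^kT,\qquad M_k=T_k^m\,|A^*\cap\{\rho>T_k\}|,\qquad S_k=A^*\cap\{T_k<\rho\leq T_{k+1}\}.
\]
Note that $\mu(S_k)\leq2^mM_k$. Apply the preceding inequality to $u=(\min\{\rho,T_{k+1}\}^\alpha-T_k^\alpha)_+$ and use \eqref{nu}. This gives
\[
M_{k+1}\lesssim\Big(\int_{S_k}a^q\,d\mu\Big)^{q^*/q}\lesssim\varepsilon^{q^*}\big(M_k+\nu_\lambda(S_k)\big)^{q^*/q}.
\]
We have $M_0\leq C_1$ for some $C_1=C_1(m)\geq1$, and $\sum_k\nu_\lambda(S_k)\leq1$. For small $\varepsilon$, induction gives $M_{k+1}\leq\frac12(M_k+\nu_\lambda(S_k))\leq C_1$, and hence $\sum_kM_k\leq2C_1+1$. So $\mu(A^*)\leq C_2$ for some $C_2=C_2(m)$. Requiring also $(1+C_2)\varepsilon^m\leq1$, we get \eqref{mass} from \eqref{nu}.

\smallskip
\emph{Step 2: decay towards the middle.} Rescale the target so that $\lambda=1$; then $V\approx1$. From now on we use only \eqref{mass}, so by exhaustion we may assume $r_1>0$. For $L\geq1$ consider the possibly empty sets
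\[
A_k=\{e^{kL}r_1\leq|x|\leq e^{-kL}r_2\}.
\]
If $A_{k+1}\neq\emptyset$, let $u$ equal $1$ on $A_{k+1}$, vanish outside $A_k$, and be affine in $\log|x|$ on the two intermediate shells. Then $\|\nabla u\|_{L^m(dx)}\lesssim L^{-1/m'}$, and H\"older's inequality gives
\[
\int\rho^{-1}|\nabla u|\,d\mu\lesssim L^{-1/m'}\mu(A_k)^{1/m'}.
\]
Use \eqref{sob} with $\tau=\sqrt\delta$, and note that $\int_{A^*}G\,d\mu\leq1$. For a sufficiently large $L=L(m,n,p)$ we get
\[
\mu(A_{k+1})^{1/m'}\leq\tfrac12\mu(A_k)^{1/m'}+C\sqrt\delta .
\]
For $k=\lceil s\log_2K\rceil$ this yields $\mu(A_k)\leq\mu(A_k)^{1/m'}\lesssim K^{-s}$.

The remaining set $A\setminus A_k$ is covered by $\lesssim\log K$ balls $B_{|x|/4}(x)$ with $x\in A$. Their doubles lie in $A^*$. By \eqref{mass}, case (i) of Lemma \ref{ball} applies to each double, and the claim follows.
\end{proof}

The last lemma provides the annuli. It would be false with balls in their place.

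\begin{lemma}\label{cover}
Let $\nu$ be a finite, absolutely continuous, compactly supported measure on $\IR^m$. Let $V>0$ and $0<\sigma\leq1$. Then $B_1$ can be covered by at most $C(m)(\nu(\IR^m)/V+\sigma^{-m})$ annuli $A$, each of outer radius at most $\sigma$ and with $\nu(A^*)\leq V$.
\end{lemma}

\begin{proof}
We choose closed balls $D_i=\bar B_{t_i}(x_i)$ successively. As long as the restriction of $\nu$ to the complement of $D_1\cup\dots\cup D_{i-1}$ has mass greater than $V$, let $D_i$ be a ball of least radius to which this restriction gives mass at least $V$. The process stops after at most $\nu(\IR^m)/V$ steps. By minimality, every ball $D$ of radius $t$ satisfies
\begin{equation}\label{greedy}
\nu\Big(D\setminus\bigcup_{t_i\leq t}D_i\Big)\leq V .
\end{equation}

Let $Z\subset\IR^m\times(0,\infty)$ consist of the points $z_i=(x_i,t_i)$ and of the points $(x,\sigma/8)$, where $x$ runs through a maximal $\sigma/8$-separated subset of $B_1$. Then $\#Z\lesssim\nu(\IR^m)/V+\sigma^{-m}$. Write $z=(x_z,t_z)$ for $z\in Z$, and put $d(x)=\dist((x,0),Z)$. On $B_1$ we have $0<d\leq\sigma/4$. The ball $B_{d(x)/4}(x)$ meets no $D_i$ with $t_i\leq d(x)/4$, so \eqref{greedy} gives
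\begin{equation}\label{whit}
\nu\big(B_{d(x)/4}(x)\big)\leq V .
\end{equation}

Choose maximal $2^k$-separated sets $Z_k\subset Z$, $k\in\mathbb Z$, with $Z_{k+1}\subset Z_k$. By a \emph{pair} we mean a pair $(z,k)$ with $z\in Z_k$ and $t_z<2^{k+3}\leq\sigma$. Given $x\in B_1$, choose $k$ with $2^{k+1}\leq d(x)<2^{k+2}$. There is then a pair $(z,k)$ with
\begin{equation}\label{assign}
2^{k+1}\leq|(x,0)-z|<2^{k+3},
\end{equation}
and we assign $x$ to it. Call a pair $(z,k)$ \emph{isolated} if $t_z\leq2^{k-6}$ and no $z'\in Z$ satisfies $2^{k-6}\leq|z'-z|<2^{k+6}$.

We claim that there are $\lesssim\#Z$ non-isolated pairs. Each $z$ occurs in at most nine pairs with $t_z>2^{k-6}$. Suppose instead that a point $z'$ as above exists. Choose $z''\in Z_{k-6}$ with $|z''-z'|<2^{k-6}$. Then $0<|z''-z|<2^{k+7}$, so one of $z,z''$ lies in $Z_{k-6}\setminus Z_{k+7}$. Charge the pair to that point. A given point is charged for at most $13$ values of $k$. For each $k$ it is charged by boundedly many $z$, because $Z_k$ is $2^k$-separated. This proves the claim.

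The points assigned to a non-isolated pair $(z,k)$ are covered by boundedly many closed balls of radius $2^{k-2}$ centred at such points. By \eqref{whit}, these balls are annuli of the required kind.

Finally, for each $z$, group the integers $k$ for which $(z,k)$ is an isolated pair into maximal intervals $[k_1,k_2]$. Then $(z,k_1-1)$ is a non-isolated pair, so there are $\lesssim\#Z$ intervals in total. By \eqref{assign}, the points assigned to the pairs of one interval lie in
\[
A=\{2^{k_1}\leq|x-x_z|\leq2^{k_2+3}\}.
\]
Suppose that a ball $D_i$ with $t_i\leq2^{k_2+4}$ meets $A^*$. Then $|z_i-z|<2^{k_2+6}$. Using isolation for $k=k_2,\dots,k_1$ in turn, we get $|z_i-z|<2^{k_1-6}$. As $t_z\leq2^{k_1-6}$, it follows that $D_i\subset B_{2^{k_1-4}}(x_z)$, which is disjoint from $A^*$. So no such ball exists, and \eqref{greedy} gives $\nu(A^*)\leq V$.
\end{proof}

We are ready to prove the local inequality.

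\begin{proof}[Proof of Theorem \ref{local}]
Let $K\geq2$, to be fixed below, and let $\delta=\min\{\delta_K,K^{-2s}\}$. Fix radii $1/2\leq r<r'\leq3/4$ and put $\sigma=(r'-r)/10$. For $\lambda>0$ let
\[
V=(\varepsilon/\lambda)^m,\qquad E_\lambda=B_r\cap\{a>K\lambda\}.
\]
We claim that
\begin{equation}\label{level}
\mu(E_\lambda)\lesssim K^{-s}\log K\,\big(\nu_\lambda(B_{r'})+\sigma^{-m}\lambda^{-m}\big).
\end{equation}
Let $E'$ be the set of $x\in E_\lambda$ for which some $t\in(0,\sigma]$ satisfies
\begin{equation}\label{stop}
\mu(B_t(x))\leq V\qquad\text{and}\qquad\int_{B_t(x)}G^q\,d\mu\leq\lambda^q\mu(B_t(x)),
\end{equation}
and let $E''=E_\lambda\setminus E'$. By \eqref{nu}, a ball $D$ that violates the second condition in \eqref{stop} satisfies
\begin{equation}\label{viol}
\mu(D)\leq2\nu_\lambda(D).
\end{equation}

Let $x\in E'$. Since $G$ is continuous and $G(x)>\lambda$, there is a smallest $t>0$ satisfying \eqref{stop}. Call the corresponding ball $B^x$. Then \eqref{viol} holds for $\frac1{10}B^x$. Case (ii) of Lemma \ref{ball}, with $\mu(B^x)$ in place of $V$, gives
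\[
\mu\big(E_\lambda\cap\tfrac12B^x\big)\lesssim K^{-s}\mu(B^x)\lesssim K^{-s}\mu\big(\tfrac1{10}B^x\big)\lesssim K^{-s}\nu_\lambda\big(\tfrac1{10}B^x\big).
\]
Vitali's covering lemma, applied to the balls $\frac1{10}B^x$, yields $\mu(E')\lesssim K^{-s}\nu_\lambda(B_{r'})$.

To estimate $\mu(E'')$, apply Lemma \ref{cover} to the restriction of $\nu_\lambda$ to $B_{r'}$, with threshold $V/4$. Let $A$ be one of the resulting annuli, with centre $x_0$, and suppose that $\mu(A\cap E'')>0$. Then $A^*\subset B_{r'}$. Decrease the outer radius of $A$ to $r_2=\sup\{|x-x_0|:x\in A\cap E''\}$. Choose $x\in A\cap E''$ with $|x-x_0|\geq r_2/2$. The ball $D=B_{r_2/4}(x)$ lies in $A^*$.

We have $\mu(D)\leq V$. Otherwise a smaller concentric ball would have $\mu$-measure exactly $V$. Since $x\notin E'$, it would satisfy \eqref{viol}, contradicting $\nu_\lambda(A^*)\leq V/4$. Hence Lemma \ref{annulus} applies and gives $\mu(A\cap E'')\lesssim K^{-s}(\log K)V$. Summing over the annuli proves \eqref{level}.

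Put $J(r)=\int_{B_r}a^p\,d\mu$ and $\lambda_0=\sigma^{-1}\mu(B_r)^{-1/m}$. Since $q<p<m$, inequality \eqref{level} and Fubini's theorem give
\begin{align*}
J(r)&\leq(K\lambda_0)^p\mu(B_r)+pK^p\int_{\lambda_0}^\infty\lambda^{p-1}\mu(E_\lambda)\,d\lambda\\
&\lesssim K^{p-s}\log K\int_{B_{r'}}G^p\,d\mu+K^p\sigma^{-p}\mu(B_r)^{1-p/m}.
\end{align*}
As $p<s$, we can now fix $K=K(m,n,p)$, and with it $\delta$, so that
\begin{equation}\label{absorb}
J(r)\leq\tfrac14J(r')+C\int_{B_1}b^p\,d\mu+C\sigma^{-p}\mu(B_r)^{1-p/m}.
\end{equation}

It remains to remove the last term. Let $\chi$ be a cut-off function between $B_r$ and $B_{r'}$ with $|\nabla\chi|\lesssim\sigma^{-1}$. Since $p/(p-1)>m'$, there is $k=k(m,p)$ with $(k-1)p/(p-1)\geq km'$. Apply \eqref{sob} to $u=\chi^k$ and use H\"older's inequality. This gives
\[
\mu(B_r)^{1-p/m}\leq\Big(\int\chi^{km'}d\mu\Big)^{1-p/m}\lesssim\int_{B_{r'}}\Big(\frac1{\sigma\rho}+\tau a+\frac b\tau\Big)^pd\mu .
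\]
Insert this into \eqref{absorb}, with $\tau$ a small multiple of $\sigma$, to get
\[
J(r)\leq\tfrac12J(r')+C(r'-r)^{-2p}\int_{B_1}(b+\rho^{-1})^p\,d\mu,\qquad\tfrac12\leq r<r'\leq\tfrac34 .
\]
As $J(3/4)<\infty$, the usual iteration over radii \cite[Lemma 6.1]{Gi} completes the proof.
\end{proof}

The global inequality follows by averaging the local one over its centre.

\begin{proof}[Proof of Theorem \ref{main}]
Replacing $(g_0,\rho)$ by $(\kappa^2g_0,\rho/\kappa)$, we may assume $\kappa=1$. Fix $0<R<r_{1,1/2}(N)$, let $\delta$ be as in Theorem \ref{local}, and put
\[
f_1=\big(|\II_\psi|+|d\log\rho|_g\big)^p\rho^m,\qquad f_2=\big(|\H_\psi|+R^{-1}+\rho^{-1}\big)^p\rho^m .
\]
It suffices to show that $\int f_1\,d\vol_{g_0}\lesssim\int f_2\,d\vol_{g_0}$ with $r_{1,1/2}(N)$ in place of $R$.

Suppose that $|\sec_{g_0}|\leq1$. For $x\in M$, the metric $\exp_x^*g_0$ on $\{|v|<\pi\}\subset T_xM$ has the same curvature bound, and its injectivity radius at the origin is at least $1$. By Jost and Karcher \cite{JK}, it has harmonic coordinates with uniform $C^1$-bounds on a ball of uniform radius about the origin. After a linear change and a dilation, we obtain a small $t=t(m,n,p)>0$ and an embedding $\Phi:B_1\to T_xM$ with $\Phi(0)=0$ and
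\[
(\exp_x\circ\,\Phi)^*g_0=t^2\gamma,\qquad|\gamma-I|\leq\delta,\qquad|\nabla\gamma|\leq1 .
\]
Thus $\psi\circ\exp_x\circ\,\Phi$ defines a $\delta$-patch with conformal factor $t\rho$. Moreover $\Phi(B_{1/2})\supset\{|v|<t/4\}$ and $\Phi(B_1)\subset\{|v|<2t\}$, and the Jacobian of $\exp_x$ is comparable to $1$ there. Theorem \ref{local} gives
\[
\int_{|v|<t/4}f_1(\exp_xv)\,dv\lesssim\int_{|v|<2t}f_2(\exp_xv)\,dv .
\]
In this inequality we let $R\uparrow r_{1,1/2}(N)$, and then we integrate over $x$. The geodesic flow preserves the Liouville measure, so every measurable $f\geq0$ satisfies
\[
\int_M\int_{|v|<r}f(\exp_xv)\,dv\,d\vol_{g_0}(x)=|B_r|\int_Mf\,d\vol_{g_0}.
\]
The theorem follows in this case.

If instead $r_{1,1/2}(M,g_0)\geq1$, we use the harmonic charts of $M$ itself. They give the analogous inequality between the integrals over the geodesic balls of radii $t/4$ and $2t$ about $x$. All such balls have $g_0$-volume comparable to $t^m$, so we can again integrate over $x$.
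\end{proof}

\appendix

\section{On the optimality of the hypotheses}

We prove the Proposition of the introduction. We use that rotationally symmetric metrics are locally conformally flat, and that every locally conformally flat metric on $S^m$ is conformally diffeomorphic to the round one \cite{Ku}.

\begin{proof}[Proof of {\rm(a)}]
Let $p=1$. For each $k$ there is a radial $u\in C_c^\infty(B_1)$ with $\|\Delta u\|_1=1$ and $\|\nabla^2u\|_1\geq k$; it is obtained by mollifying and cutting off the fundamental solution. Fix a rotationally symmetric sphere in $\IR^{m+1}$ that contains a flat disc. Replace about $\eta^{-m}$ disjoint subdiscs of radius $\eta$ by translates of the graph of $\eta^2u(\cdot/\eta)$. The resulting sphere is locally conformally flat. The slopes of the graphs tend to zero with $\eta$. Hence $\|\H\|_1\lesssim1$ and $\|\II\|_1\gtrsim k$ for small $\eta$.

Let $p>m$. Shrink the $m$-dimensional catenoid by the factor $\eta$. Over $\{1\leq|x|\leq2\}$, both of its sheets converge smoothly to the horizontal hyperplane as $\eta\to0$. Interpolate each sheet to this hyperplane there, and close it with a fixed rotationally symmetric immersed cap. This gives rotationally symmetric immersed spheres with bounded volume and bounded $|\H|$. However, $\|\II\|_p\geq c\,\eta^{m/p-1}\to\infty$.

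Let $p=m\geq3$. The Veronese map $Y(\xi)=\sqrt{m/(m-1)}\,(\xi\otimes\xi-I/m)$ immerses $S^{m-1}$ minimally into the unit sphere of the traceless symmetric matrices. It induces the metric $c^2g_{S^{m-1}}$ with $c^2=2m/(m-1)$. The cone over $Y$ is therefore minimal, and it is not flat since $m\geq3$.

Take a regular plane curve $(u_1,u_2)$ that meets the origin only at its two endpoints, near which it runs along the second axis. Then $(t,\xi)\mapsto(u_1(t)Y(\xi),u_2(t)\xi)$ defines an immersion of $S^m$. Its metric
\[
(\dot u_1^2+\dot u_2^2)\,dt^2+(c^2u_1^2+u_2^2)\,g_{S^{m-1}}
\]
is rotationally symmetric. Let the curve consist of a fixed arc scaled by $\eta$, the segment $[\eta,1]\times\{0\}$, and a second fixed arc. By scale invariance, $\int|\H|^m$ does not depend on $\eta$. The conical part contributes a positive multiple of $\log(1/\eta)$ to $\int|\II|^m$.
\end{proof}

\begin{proof}[Proof of {\rm(b)}]
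Take a cubic block of $k^3$ period cells of the Schwarz P minimal surface. Close its $6k^2$ boundary curves with translates of six fixed caps. The resulting closed surface $\Sigma_k$ satisfies $\int|\H|^p\lesssim k^2$ and $\int|\II|^p\gtrsim k^3$.
\end{proof}

Both $\vol(\Sigma_k)$ and $|\chi(\Sigma_k)|$ are $O(k^3)$. These surfaces therefore also show that, for $m=2$, the second term in Corollary \ref{closed} has the correct order.

\begin{proof}[Proof of {\rm(c)}]
Fix $k$ and embed $\Sigma_k\times D^{m-2}$ in a coordinate ball of $M$, where $D^{m-2}$ is a closed disc. Fix also a sphere in $\IR^{m-1}$ that contains a flat piece. Dilate this sphere by a large factor $L$ and join it to a fixed flat disc through a fixed neck. This gives immersions $\iota_L:D^{m-2}\to\IR^{m-1}$ that agree near the boundary. As $L\to\infty$, their volume tends to infinity and the mean value of $|\H_{\iota_L}|^p$ tends to zero.

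Consider the product immersions of $\Sigma_k\times D^{m-2}$ into $\IR^3\times\IR^{m-1}\subset\IR^{2m}$. By the relative form of Whitney's immersion theorem, they extend to immersions of $M$ that do not depend on $L$ outside $\Sigma_k\times D^{m-2}$. As $L\to\infty$, the lower limit of $\|\II\|_p/\|\H\|_p$ is at least the corresponding quotient for $\Sigma_k$. By (b), this is arbitrarily large.
\end{proof}

\begin{thebibliography}{DKM2}

\bibitem[AM]{AM} E. Acerbi, G. Mingione, \emph{Gradient estimates for a class of parabolic systems}, Duke Math. J. 136 (2007).

\bibitem[CP]{CP} L. Caffarelli, I. Peral, \emph{On $W^{1,p}$ estimates for elliptic equations in divergence form}, Comm. Pure Appl. Math. 51 (1998).

\bibitem[CDPX]{CDPX} A. Cohen, R. DeVore, P. Petrushev, H. Xu, \emph{Nonlinear approximation and the space $BV(\IR^2)$}, Amer. J. Math. 121 (1999).

\bibitem[DKM1]{DKM1} C. De Filippis, T. Kuusi, G. Mingione, \emph{Nonlinear Calder\'on-Zygmund theorems}, arXiv:2612.00590.

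\bibitem[DKM2]{DKM2} C. De Filippis, T. Kuusi, G. Mingione, \emph{Degenerate nonlinear Calder\'on-Zygmund theory}, arXiv:2612.24265.

\bibitem[DDM]{DDM} S. Della Corte, A. Diana, C. Mantegazza, \emph{Uniform Sobolev, interpolation and geometric Calder\'on-Zygmund inequalities for graph hypersurfaces}, arXiv:2304.04013.

\bibitem[Gi]{Gi} E. Giusti, \emph{Direct methods in the calculus of variations}, World Scientific, 2003.

\bibitem[GNY]{GNY} A. Grigor'yan, Y. Netrusov, S.-T. Yau, \emph{Eigenvalues of elliptic operators and geometric applications}, Surveys in Differential Geometry IX, 2004.

\bibitem[GP]{GP} B. G\"uneysu, S. Pigola, \emph{Nonlinear Calder\'on-Zygmund inequalities for maps}, arXiv:1712.01336.

\bibitem[Ha]{Ha} A. Hassannezhad, \emph{Conformal upper bounds for the eigenvalues of the Laplacian and Steklov problem}, J. Funct. Anal. 261 (2011).

\bibitem[Hu]{Hu} J. Hutchinson, \emph{Second fundamental form for varifolds and the existence of surfaces minimising curvature}, Indiana Univ. Math. J. 35 (1986).

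\bibitem[Ik]{Ik} T. Ikonen, \emph{Singular sets of conformal curves are discrete}, arXiv:2611.21505.

\bibitem[Ili]{Ili} A. Iliashenko, \emph{Discreteness of critical points and fibres and two-map unique continuation for conformal $\phi$-curves and weakly-conformal $k$-harmonic maps}, arXiv:2611.36533.

\bibitem[Ilm]{Ilm} T. Ilmanen, \emph{Singularities of mean curvature flow of surfaces}, preprint (1995), arXiv:2601.21133.

\bibitem[JK]{JK} J. Jost, H. Karcher, \emph{Geometrische Methoden zur Gewinnung von a-priori-Schranken f\"ur harmonische Abbildungen}, Manuscripta Math. 40 (1982).

\bibitem[Ku]{Ku} N. Kuiper, \emph{On conformally-flat spaces in the large}, Ann. of Math. 50 (1949).

\bibitem[KLL]{KLL} E. Kuwert, T. Lamm, Y. Li, \emph{Two-dimensional curvature functionals with superquadratic growth}, J. Eur. Math. Soc. 17 (2015).

\bibitem[KL]{KL} E. Kuwert, Y. Li, \emph{$W^{2,2}$-conformal immersions of a closed Riemann surface into $\IR^n$}, arXiv:1007.3967.

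\bibitem[Li]{Li} P. Lindqvist, \emph{On the definition and properties of $p$-superharmonic functions}, J. Reine Angew. Math. 365 (1986).

\bibitem[MQ]{MQ} S. Ma, J. Qing, \emph{On $n$-superharmonic functions and some geometric applications}, arXiv:1810.10561.

\bibitem[MS]{MS} J. Michael, L. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\IR^n$}, Comm. Pure Appl. Math. 26 (1973).

\bibitem[Uh]{Uh} K. Uhlenbeck, \emph{Regularity for a class of non-linear elliptic systems}, Acta Math. 138 (1977).

\end{thebibliography}

\end{document}
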